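# Hydrodynamic limit and Fourier's law for an anharmonic chain with thermal and mechanical boundary forces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study an unpinned chain of anharmonic oscillators whose only bulk noise is a random flip of the velocities. Its ends are coupled to thermostats and pulled by constant forces. The potential is strictly convex, and quadratic outside a bounded set. No parameter is assumed small. In the diffusive scaling, every limit point of the stretch and energy profiles is a weak solution of a nonlinear boundary value problem with the Green–Kubo conductivity. In the stationary state the energy per particle is bounded and the current is $O(1/n)$. For an even potential without tension the limit is unique, and Fourier's law holds at arbitrary bath temperatures.

**Keywords:** hydrodynamic limit; anharmonic chain; Fourier's law; non-gradient systems.

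## 1. Introduction

Deriving Fourier's law from Hamiltonian mechanics is an old open problem [BLR]. A more accessible version adds an energy conserving noise to the equations of motion. The simplest such noise reverses each velocity at Poisson times. It moves no energy, so all transport is due to the springs.

For harmonic springs the second moments obey closed equations, and the periodic chain is treated in [S, KOS18]. Komorowski, Olla and Simon [KOS21] obtained the limit of the mean profiles in the presence of thermostats and tension. They named two open problems: Fourier's law in the stationary state, and anharmonic springs. A law of large numbers for the pinned harmonic chain appeared recently [KOS26].

For anharmonic springs, Bernardin and Olla [BO] constructed the stationary state and proved that the Green–Kubo formula converges. They left open whether the stationary energy per particle is bounded and whether the current is of order $1/n$. Olla and Sasada [OS] derived the equilibrium fluctuations for a restricted anharmonicity and a much stronger noise, which acts also on the positions. According to [KOS26], equilibrium fluctuations are all that can be treated for typical anharmonic chains in the diffusive scale.

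The present article treats the open anharmonic chain with flips, far from equilibrium. There are three difficulties.

*Large energies.* The current grows like the energy, so the entropy does not control it. Half an oscillation of one particle exchanges its two stretches. We use this to reduce the current to a gradient plus a term whose mean square is bounded by the energy (Proposition 4.1).

*The stationary state.* Even after this reduction, the bounds on energy and entropy production close directly only for a small temperature difference. We close them for all temperatures by following the logarithm of the energy profile along the current (Section 7.2).

*The current is not a gradient.* Varadhan's method [Va, KL] needs a spectral gap and a sector condition for the noise, and flips have neither. We prove instead a Poincaré inequality for the full dynamics (Proposition 9.2), and combine it with a localization of the resolvent.

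Several tools are borrowed. The block estimates come from [GPV], and the description of stationary measures follows [FFL]. The parity argument for the Green–Kubo formula is from [BO]. A negative Sobolev norm was used against large energies in [B]. We also use a commutator estimate in the style of [AF], Hörmander's use of the Campbell–Hausdorff formula [H], Malliavin's integration by parts, and the Bochner identity of [BE].

One limitation should be stated at once. We prove that the conductivity is continuous, but not that it is Lipschitz. We therefore do not know uniqueness for the general system, and in that case the convergence is along subsequences.

Section 2 describes the model and Section 3 states the results. Section 4 lists the intermediate results, from which the theorems are deduced in Section 5. Sections 6–10 prove the intermediate results, and the appendix solves two divergence equations.

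## 2. Preliminaries

### 2.1 Open chain of oscillators

Throughout,
$$V(r)=\tfrac12r^2+U(r),\qquad U\in C_c^\infty(\mathbb R),\qquad V''>0 .$$
A configuration is $\omega=(r_1,\dots,r_n,p_0,\dots,p_n)$. The energies are $e_x=p_x^2/2+V(r_x)$ and $e_0=p_0^2/2$. Let
$$A_x=p_x(\partial_{r_x}-\partial_{r_{x+1}})+F_x\partial_{p_x},\qquad F_x=V'(r_{x+1})-V'(r_x).$$
At the ends we set $V'(r_0)=\tau_-$, $V'(r_{n+1})=\tau_+$ and $\partial_{r_0}=\partial_{r_{n+1}}=0$. Let $S_xf=f(\omega^x)-f(\omega)$, where $\omega^x$ has $p_x$ reversed. The process $\omega(t)$ has generator $n^2L_n$, where
$$L_n=\sum_{x=0}^nA_x+\gamma\sum_{x=1}^{n-1}S_x+\tilde\gamma\sum_{x=0,n}(T_x\partial_{p_x}^2-p_x\partial_{p_x}),\qquad T_0=T_-,\quad T_n=T_+ .$$
The constants $\gamma,\tilde\gamma,T_\pm>0$ and $\tau_\pm\in\mathbb R$ are arbitrary. This is the model of [BO]. Flipping the end particles too, as in [KOS21], would change only some constants below.

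### 2.2 Notations

- On the infinite chain, $A=\sum A_x$, $S=\sum S_x$ and $L=A+\gamma S$. The shifts are $\theta_x$, and $\nabla\varphi=\theta_1\varphi-\varphi$.

- The conserved quantities $w_x=(r_x,e_x)$ satisfy $Aw_x=\mathbf j_{x-1}-\mathbf j_x$, where $\mathbf j_x=(-p_x,j_x)$ and $j_x=-p_xV'(r_{x+1})$.

- Let $\mathcal D=\{(r,e):e>V(r)\}$. For $w\in\mathcal D$, $\mu_w$ is the product measure with weights $e^{\lambda\cdot w_x}$ and mean $w$. We write $\lambda=(\tau/T,-1/T)$, which defines $T(w)$ and $\tau(w)$. On $\partial\mathcal D$, $\mu_w$ is a point mass, $T=0$ and $\tau=V'(r)$. We put $\bar\varphi(w)=\int\varphi\,d\mu_w$. The parameters $w_\pm,\lambda_\pm$ correspond to $(T_\pm,\tau_\pm)$.

- $\mathsf e_x=1+r_x^2+p_x^2$ and $\mathcal E=n^{-1}\sum_x\mathsf e_x$. In bounds on local functions, $\mathsf e$ is a sum of $\mathsf e_x$ over a bounded set of sites. We write $f\lesssim g$ for $f\le Cg$.

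- A function is *odd at $x$* if it changes sign with $p_x$. $P$ is the average over the signs of all momenta, and $Q=1-P$.

- A *representation* of a local function is an identity $\varphi=Lf+\sum_yh_y$. Here $f$ is $C^1$, $h_y$ is continuous and odd at $y$, the sum is finite, and all functions are local with polynomial growth. Its *reduced remainder* is $\tilde h=\sum_y\theta_{-y}h_y$. If $g^o$ is the part of $g$ that is odd at $x$, then
$$A_xg=Lg^o+h,\qquad h=A_x(g-g^o)-\gamma Sg^o-\sum_{y\ne x}A_yg^o ,\tag{2.1}$$
and $h$ is odd at $x$.

- A *box* consists of consecutive momenta and all the stretches adjacent to them. Its *slices* are the level sets of its total stretch and total energy. A slice is a smooth sphere, or a point, in which case we call it degenerate. A local function is *balanced* if it has mean zero on the slices of some box, and hence of every larger box. Gradients, odd functions and functions $Lf$ are balanced.

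### 2.3 The conductivity

Fix $w\in\mathcal D$. Let $\mathcal H$ be the Hilbert space obtained from local functions with the product $\langle\!\langle f,g\rangle\!\rangle=\sum_x\mathrm{Cov}_{\mu_w}(f,\theta_xg)$. With $\hat\jmath=-p_0(V'(r_1)-\tau)$, set
$$\kappa(T,\tau)=T^{-2}\lim_{z\downarrow0}\langle\!\langle\hat\jmath,(z-L)^{-1}\hat\jmath\rangle\!\rangle .$$
Section 9 shows that the limit exists, that $\kappa$ is continuous, and that $0<\kappa\le\sup V''/2\gamma$.

## 3. Hydrodynamic limits: statements of the main results

Let $w^n(t)=n^{-1}\sum_{x=1}^nw_x(t)\delta_{x/n}$, and fix $t_*>0$. Let $\tilde\nu\propto\exp(\sum_x\lambda_x\cdot w_x)$, where $\lambda_x$ interpolates linearly between $\lambda_-$ and $\lambda_+$ and $w_0=(0,e_0)$. We consider two settings.

**(I)** The initial law $\mu_n$ satisfies $H(\mu_n|\tilde\nu)\lesssim n$. The measures $w^n(0)$ converge weakly, in probability, to a profile $w^{\rm in}=(r^{\rm in},e^{\rm in})\in L^1(0,1)$.

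**(S)** The initial law is stationary, absolutely continuous, and has all moments. For even $V$ there is exactly one such law, by [BO, Proposition 1] and the Lyapunov bound in its proof.

The macroscopic equations are
$$\partial_tr=\frac1{2\gamma}\partial_u^2\tau,\qquad\partial_te=\partial_u\Big(\kappa(T,\tau)\,\partial_uT+\frac1{2\gamma}\tau\,\partial_u\tau\Big),\tag{3.1}$$
with $(T,\tau)=(T_-,\tau_-)$ at $u=0$ and $(T,\tau)=(T_+,\tau_+)$ at $u=1$.

A *weak solution* is a function $w\in L^1((0,t_*)\times(0,1))$ with values in $\overline{\mathcal D}$ and the following properties.

- For a.e. $t$, $T$ and $\tau$ belong to $H^1(0,1)$ and take the prescribed boundary values.
- $\partial_uT$, $\partial_u\tau$ and $\tau\partial_u\tau$ are integrable on $(0,t_*)\times I$ for every compact $I\subset(0,1)$.
- (3.1) holds in distributions, with $\kappa\partial_uT=0$ where $T=0$.

**Theorem 3.1 (Hydrodynamic limit).** *In setting (I), the laws of $w^n$ are tight in $L^1(0,t_*;H^{-1}(0,1))$. Every limit point is concentrated on weak solutions of (3.1) with initial datum $w^{\rm in}$.*

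In setting (S) the mean current $J_n=\mathbb E j_x$ does not depend on $x$.

**Theorem 3.2 (Stationary state).** *In setting (S),*
$$\max_x\mathbb E\,\mathsf e_x\lesssim1,\qquad|J_n|\lesssim1/n .$$
*The laws of $w^n$ are tight, and every limit point is concentrated on weak solutions of (3.1).*

When $r=0$ and $V$ is even, $T$ is a function of $e$. Put $\mathcal K(e)=\int_0^{T(0,e)}\kappa(T',0)\,dT'$. This function is increasing and Lipschitz.

**Theorem 3.3 (Heat equation and Fourier's law).** *Let $V$ be even and $\tau_\pm=0$.*

*(i) In setting (I), let $r^{\rm in}=0$ and let $e^{\rm in}$ be bounded. For every $t$, $w^n(t)$ converges in probability to $(0,e(t))$ in the sense of distributions. Here $e$ is the bounded solution of $\partial_te=\partial_u^2\mathcal K(e)$ with boundary temperatures $T_\pm$ and initial datum $e^{\rm in}$.*

*(ii) In setting (S), $w^n(0)$ converges in the same sense to $(0,e_*)$, where $\mathcal K(e_*)$ is affine with boundary temperatures $T_\pm$. Moreover,*
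$$\lim_{n\to\infty}nJ_n=\int_{T_+}^{T_-}\kappa(T,0)\,dT .$$

## 4. Sketch of the proof and intermediate results

In setting (I) we condition on an event $\{\mathcal E(0)\le C\}$ whose probability tends to one. This preserves the assumptions and makes all moments finite.

An integral $\int$ without limits is over $[0,t_*]$, and $\iint$ is over $[0,t_*]\times[0,1]$. We write
$$\mathsf E\varphi=\mathbb E\int\varphi(\omega(s))\,ds,\qquad\langle\varphi\rangle=n^{-1}\sum_x\mathsf E\,\theta_x\varphi .$$
Sums run over the bulk, and a macroscopic coefficient in a sum is evaluated at $(s,x/n)$.

### 4.1 Exact identities

**Proposition 4.1.** *Let $\Phi=(p_0^2+r_0V'(r_1))/4\gamma$.*

*(a) If $\psi$ is smooth and $|\psi'|\lesssim\mathsf e^\alpha$ with $\alpha\in\{0,\frac12\}$, then $\nabla\psi(r_0)=Lf_\psi+h_\psi$. Both $f_\psi=f_\psi(r_0,r_1,p_0)$ and $h_\psi$ are odd at $0$, and $|f_\psi|+|h_\psi|\lesssim\mathsf e^{\alpha+1/2}$. If $\psi$ is bounded, so is $f_\psi$. Also, $\nabla e_0$ has a representation with $|f|+|h_y|\lesssim\mathsf e$.*

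*(b) We have $j_0=-\nabla\Phi+Lf_*+h_*$, where $h_*$ is odd at $0$ and*
$$|h_*|\lesssim\mathsf e^{3/4},\qquad h_*^2\le C\mathsf e+Lk_*,\qquad|f_*|+|k_*|\lesssim\mathsf e .$$

*(c) We have $4\gamma\Phi=\Phi^++\nabla\Phi_1+Lf_1+O(\mathsf e^{1/2})$. Here $\Phi_1,f_1$ are quadratic polynomials and $\Phi^+=(p_0^2+r_0^2+r_0r_1+r_1^2)/3$.*

Note that $4\gamma\bar\Phi=T+r\tau=\overline{r_0V'(r_0)}$.

### 4.2 Entropy production and energy

Let
$$\sigma=-(\lambda_+-\lambda_-)\cdot\sum_{x=0}^{n-1}\mathbf j_x,\qquad\mathfrak D=1+n^{-1}H(\mu_n|\tilde\nu)+\tfrac12\mathsf E\sigma .$$
In setting (S) the entropy term is omitted.

**Proposition 4.2.** *We have $\mathfrak D\ge1$. Consider at most $e^n$ families $h^i_x(s,\omega)$, with $h_x^i$ odd at $x$. For every $a>0$,*
$$\mathbb E\max_i\Big(\Big|\int\sum_xh^i_x\Big|-\frac a{2\gamma}\int\frac1n\sum_x(h_x^i)^2\Big)_+\lesssim\frac{\mathfrak D}a .\tag{4.1}$$
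*With $\partial^*=p_0/T_--\partial_{p_0}$, and likewise at the right end,*
$$\mathbb E\Big|\int\partial^*g\Big|\lesssim(\mathfrak D\,\mathsf Eg^2/n)^{1/2}.\tag{4.2}$$
*In setting (I), $\mathbb E\,\mathcal E(t_*)\lesssim\mathfrak D$.*

**Proposition 4.3.** *Let $\phi(u)=u^2(1-u)^2$ and $\mathcal E_\phi=n^{-1}\sum\phi\,\mathsf e_x$. The quantities*
$$\mathfrak D,\qquad\max_x\mathsf E\,\mathsf e_x,\qquad\max_x n|\mathsf Ej_x|,\qquad\sup_t\mathbb E\,\mathcal E(t),\qquad\mathbb E\sup_t\mathcal E_\phi(t),\qquad n^{-1}\mathbb E\sup_t\mathcal E(t)$$
*are bounded. For smooth Lipschitz $\psi$ and smooth $G$, $\int G(s)(\psi(r_1)-\bar\psi(w_-))\,ds\to0$ in $L^1$, and likewise at the right end. The profiles $x/n\mapsto\mathsf E\theta_x\Phi$ are asymptotically equicontinuous, and their boundary values tend to $t_*\bar\Phi(w_\pm)$.*

### 4.3 Local equilibrium

**Proposition 4.4.** *Suppose that $w^n\to w$ in law along a subsequence. Then $w$ is a function with values in $\overline{\mathcal D}$. Let $\zeta\in C_c(0,1)$ be nonnegative. Let $\varphi(s,u,\omega)$ be continuous and local, with $|\varphi|\lesssim\mathsf e+\zeta\sum_{|y|\le C}\theta_yh_*^2$. Then, jointly in law with $w^n$,*
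$$\int\frac1n\sum_x\theta_x\varphi\to\iint\bar\varphi(s,u,w),\qquad\int\frac1{n^2}\sum_x\zeta\,\mathsf e_x^2\to0 .$$

### 4.4 The fluctuation–dissipation relation

Let $\boldsymbol\psi=(r_0,(1+r_0^2)^{1/2})$.

**Proposition 4.5.** *There is a continuous $\mathbf D:\mathcal D\to\mathbb R^2$ such that*
$$d\bar\Phi+\mathbf D\cdot d\bar{\boldsymbol\psi}=\kappa\,dT+\tau\,d\tau/2\gamma .\tag{4.3}$$
*For all $w\in\mathcal D$ and $\varepsilon>0$, the function $h_*+\mathbf D(w)\cdot\nabla\boldsymbol\psi$ has a representation with $|f|\lesssim\mathsf e^{1/2}$, $|h_y|\lesssim\mathsf e^{3/4}$ and $\|\tilde h\|_{L^2(\mu_w)}\le\varepsilon$.*

By Dynkin's formula, terms $Lf$ are negligible. By (4.1), odd terms are controlled by their mean square. Propositions 4.1(b) and 4.5 thus replace the current by $-\nabla\Phi-\mathbf D\cdot\nabla\boldsymbol\psi$, and (4.3)'s right side identifies the result.

## 5. Proofs of the hydrodynamic limit theorems

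### 5.1 Proof of Theorems 3.1 and 3.2

The bounds in Theorem 3.2 are part of Proposition 4.3.

**Tightness.** By Dynkin's formula, $\int\sum_xH\,\theta_xLf$ is the sum of three terms: an increment of $n^{-2}\sum H\theta_xf$, a similar term with $\partial_sH$, and a martingale. The bracket of the martingale is $\lesssim n^{-2}\int\sum H^2\theta_xf^2$.

Apply this to Proposition 4.1(b) and to $2\gamma p_0=\nabla V'(r_0)-Lp_0$. With (4.1) and Proposition 4.3 we get, for $G\in C_c^\infty(0,1)$,
$$\mathbb E|\langle w^n(t)-w^n(s),G\rangle|\lesssim|t-s|^{1/2}+n^{-1}.\tag{5.1}$$
Together with $\sup_t\mathbb E\,\mathcal E(t)\lesssim1$, this gives tightness. Let $w$ be a limit point. By Propositions 4.3 and 4.4, the Dynkin terms vanish in probability if $|f|\lesssim\mathsf e^{1/2}$. They also vanish if $|f|\lesssim\mathsf e$ and $H$ has compact support in $u$.

**Regularity.** Let $\psi$ be smooth and Lipschitz. Apply (4.1) to $Gh_\psi$ for finitely many smooth $G$, sum by parts, and pass to the limit. Then let the family increase to a dense set. This gives
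$$\mathbb E\sup_G\Big\{-\iint\bar\psi(w)\,\partial_uG+\int\big[G(1)\bar\psi(w_+)-G(0)\bar\psi(w_-)\big]-C\iint G^2\,\overline{h_\psi^2}(w)\Big\}\lesssim1 .$$
Hence $\bar\psi(w)$ takes the boundary values $\bar\psi(w_\pm)$, and $|\partial_u\bar\psi(w)|\le\bar{\mathsf e}^{1/2}g$ with $\mathbb E\iint g^2\lesssim1$. This derivative vanishes where $T=0$, because $\overline{h_\psi^2}$ does.

For $\psi=(1+r^2)^{1/2}$ we have $\bar\psi\approx\bar{\mathsf e}^{1/2}$. So on an interval $I$,
$$\sup_I\bar{\mathsf e}(t,\cdot)\lesssim(1+\|g(t)\|_2^2)\int_I\bar{\mathsf e}(t,u)\,du .$$
If $I$ is compact in $(0,1)$, the last integral is bounded in $t$ by Proposition 4.3. Hence $\bar{\mathsf e}\in L^2((0,t_*)\times I)$.

Now approximate $rV'(r)$ by Lipschitz functions, and use the uniform bound of Proposition 4.1(a) with $\alpha=\frac12$. We obtain $|\partial_u\bar\Phi|\le\bar{\mathsf e}\,g'$ with $g'\in L^2$, and $\partial_u\bar\Phi=0$ where $T=0$. Since $\tau=r+\overline{U'}$ and $T=4\gamma\bar\Phi-r\tau$, the first two properties of a weak solution follow. The equation for $r$ follows from $2\gamma p_0=\nabla V'(r_0)-Lp_0$.

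**The energy flux.** Let $H$ be smooth, with compact support in $u$. The variables $\mathcal J_n(H)=\int\sum H\theta_xh_*$ are tight by (4.1). Let $\mathcal J(H)$ be a limit, taken jointly with $w$. By Proposition 4.1(b) and (4.3), it remains to prove
$$\mathcal J(H)=-\iint H\,\mathbf 1_{T>0}\,\mathbf D(w)\cdot\partial_u\bar{\boldsymbol\psi}(w).\tag{5.2}$$

Take $\chi\in C_c^\infty(\mathcal D)$ with values in $[0,1]$, and $\varepsilon>0$. By compactness, $\chi=\sum\chi_\alpha$ with smooth $\chi_\alpha\ge0$ having the following property. On the support of $\chi_\alpha$ we have $|\mathbf D-\mathbf D_\alpha|\le\varepsilon$ for a constant $\mathbf D_\alpha$, and one fixed representation of $h_*+\mathbf D_\alpha\cdot\nabla\boldsymbol\psi$ has $\|\tilde h\|_{L^2(\mu_w)}\le\varepsilon$.

Let $\mathbf D^\chi=\sum\chi_\alpha\mathbf D_\alpha$, and let $w^k$ be the average of $w_x$ over $|x|\le k$. For $G$ smooth with compact support in $u$, write
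$$Hh_*+G\cdot\nabla\boldsymbol\psi=\sum_\alpha H\chi_\alpha(w^k)(h_*+\mathbf D_\alpha\cdot\nabla\boldsymbol\psi)+H(1-\chi(w^k))h_*+(G-H\mathbf D^\chi(w^k))\cdot\nabla\boldsymbol\psi .$$
Insert the representations. For each coefficient $F(w^k)$, use $FLf=L(Ff)-fAF$.

The function $fAF$ is a sum of two terms, each odd at one end of the block. The gradient of $F$ has compact support, and $|f|\lesssim\mathsf e^{1/2}$. So the $\mu_w$-mean square of $fAF$ is $O(\bar{\mathsf e}/k)$.

Collect the terms that are odd at a given site, and apply (4.1). Let $n\to\infty$ using Proposition 4.4, and then let $k\to\infty$. The result is
$$\mathbb E\sup_G\Big(\Big|\mathcal J(H)+\iint G\cdot\partial_u\bar{\boldsymbol\psi}\Big|-Ca\iint\big[\varepsilon^2+H^2(1-\chi(w))^2\,\overline{h_*^2}+|G-H\mathbf D^\chi(w)|^2\,\bar{\mathsf e}\big]\Big)_+\lesssim\frac1a .$$
Let $G\to H\mathbf D^\chi(w)$, then $\varepsilon\to0$, then $\chi\uparrow\mathbf 1_{\mathcal D}$, and finally $a\to\infty$. Since $\overline{h_*^2}\lesssim\bar{\mathsf e}$ and $\overline{h_*^2}=0$ where $T=0$, we obtain (5.2). ∎

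### 5.2 Proof of Theorem 3.3

**Identification of the profile.** Suppose that $v,k\in L^1$ and $\partial_tv=\partial_u^2k$, with $k=0$ at the boundary in the very weak sense. Then
$$\|v(t+h)\|_{H^{-1}}^2-\|v(t)\|_{H^{-1}}^2=-\int_0^1(v(t)+v(t+h))\int_t^{t+h}k\,ds\,du .$$
Assume that $vk\ge0$, and that $v,k$ are both in $L^2$ or both bounded below. Integrate in $t$, divide by $h$, and let $h\to0$, using Fatou's lemma in the second case. We find that $\|v\|^2_{H^{-1}}$ decreases by at least $2\iint vk$.

In setting (I) we use this with $v(0)=0$. In setting (S) we use that a nonincreasing stationary process is constant. In both cases $vk=0$ a.e.

First take $v=r$ and $k=\tau/2\gamma$. As $V$ is even, $r\tau>0$ unless $r=0$. Thus $r=\tau=0$, and $\partial_te=\partial_u^2\mathcal K(e)$.

Let $y(u)$ be a limit of the profiles $\mathsf E\theta_x\Phi$. Since $\Phi^+\ge0$, Proposition 4.1(c) and Fatou's lemma give $\mathbb E\int\bar\Phi(w(s,u))\,ds\le y(u)$. Here $4\gamma\bar\Phi=T$. As $u\to0$ we have $4\gamma y(u)\to t_*T_-$, and $T(s,u)\to T_-$ for a.e. $s$. By Scheffé's lemma the latter convergence holds in $L^1$. The same is true at $u=1$. So the boundary condition for $\mathcal K(e)$ holds in the very weak sense.

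Let $e'$ be $e_*$ in setting (S). In setting (I), let $e'$ be the bounded solution, whose existence is classical [Vz]. Taking $v=e-e'$ and $k=\mathcal K(e)-\mathcal K(e')$ gives $e=e'$. Convergence at fixed times follows from (5.1).

**The mean current.** Rare events could still contribute to $nJ_n$, and we must exclude this. Take $t_*=1$ and a subsequence along which $nJ_n\to J$. Put
$$J^\infty=J-\int_{T_+}^{T_-}\kappa(T,0)\,dT,\qquad y^\infty=y-\bar\Phi(0,e_*).$$
The function $y^\infty$ is continuous and nonnegative, and vanishes at both ends. By Proposition 4.1(b), the distribution $R=\partial_uy^\infty+J^\infty$ is given by
$$R(H)=\lim\mathbb E\mathcal J_n(H)-\mathcal J(H).$$

Let $\mathcal Q_n=\int n^{-1}\sum H^2\theta_xh_*^2$. It converges in probability to a constant $\mathcal Q$. Apply Fatou's lemma to the nonnegative functions $C\mathsf e+Lk_*-h_*^2$ and $\Phi^+-(p_0^2+r_0^2)/6$, and use Proposition 4.1(c). This gives
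$$\limsup\mathbb E\mathcal Q_n-\mathcal Q\lesssim\int_0^1H^2y^\infty .$$

Also $\mathcal J_n(H)\to\mathcal J(H)$ in probability. So only events of vanishing probability contribute to $R(H)$. Applying (4.1) on these events yields $|R(H)|\lesssim a^{-1}+a\int_0^1H^2y^\infty$ for every $a>0$. Therefore
$$\partial_uy^\infty=-J^\infty+g\sqrt{y^\infty},\qquad g\in L^2(0,1).$$

Suppose that $J^\infty\ge0$, and let $d(u)=\int_0^ug^2$. Integrating from $0$ gives first $\sup_{[0,u]}y^\infty\le u\,d(u)$, and then $J^\infty u\le u\,d(u)$. Letting $u\to0$ gives $J^\infty=0$. If $J^\infty\le0$, argue from the right end. ∎

## 6. Exact identities: proof of Proposition 4.1

Let $\varphi(r_0,r_1)$ be smooth and antisymmetric. Put
$$s=r_0+r_1,\qquad W=V(r_0)+V(r_1),\qquad a=|r_1-r_0|+|p_0| .$$
At fixed $s$, the quotient $\varphi/F_0$ is smooth and even in $r_1-r_0$. Hence it is a smooth function $k(W,s)$. Since $A_0$ conserves $s$ and $W+p_0^2/2$, the function
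$$g=\int_0^{p_0}k\big(W+\tfrac12(p_0^2-p^2),s\big)\,dp$$
solves $A_0g=\varphi$. It is odd at $0$. So $\varphi=Lg+h$, with $h=2\gamma g-A'g$ and $A'=A_{-1}+A_1$.

Half a period of the flow of $A_0$ exchanges $r_0,r_1$ and reverses $p_0$. So $-2g$ is the integral of $\varphi$ over that half period. The flow is uniformly Lipschitz for bounded times. The half period is of order one, with gradient $O(1/a)$. Hence, along the orbit,
$$|g|\lesssim\sup|\varphi|,\qquad|\mathrm{grad}\,g|\lesssim\int|\mathrm{grad}\,\varphi|\,dt+a^{-1}\sup|\varphi| .\tag{6.1}$$

**(a)** The claims on $\psi$ follow from (6.1). With $\varphi_*=r_0U'(r_1)-r_1U'(r_0)$, we have
$$L\big((p_0+p_1)r_1\big)=4\gamma\nabla\Phi+\varphi_*-2\gamma(p_0+p_1)r_1,\tag{6.2}$$
$$\nabla(r_0V'(r_1))=(r_1-r_0)V'(r_2)+A_1(r_0p_1).$$
These identities, with (6.1) and (2.1), represent $\nabla p_0^2$, and so $\nabla e_0$.

**(b)** We have
$$j_0=-\tfrac12(p_0+p_1)r_1+L(r_1^2/4)-p_0U'(r_1).$$
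By (6.2), we may take $h_*=-p_0U'(r_1)-h/4\gamma$, where $g,h$ now correspond to $\varphi_*$. Since $|\varphi_*|\lesssim a$, only $A'g$ needs an estimate.

If $a\ge C(1+|s|)$, the stretches cross the support of $U$ with speed of order $a$. Then $\mathrm{grad}\,g$ is bounded, by (6.1). It is also bounded on compact sets. So assume that $a\lesssim|s|$ and that $s$ is large, say positive.

When one stretch $\rho$ lies in the support of $U$,
$$\xi:=\frac s2-\frac Ws=\rho-\frac{\rho^2/2+V(\rho)}s .$$
Hence $\varphi_*/F_0=k(\xi,1/s)$, with $k$ smooth and compactly supported in $\xi$. Let $\zeta=\xi-p_0^2/2s$. It is conserved by $A_0$, and
$$g=\int_0^{p_0}k(\zeta+p^2/2s,1/s)\,dp .$$
The integrand is supported on a set of length $\lesssim(s/(1+|\zeta|))^{1/2}$, and $|\zeta|\lesssim s$. It follows that
$$A'g=A\zeta\int_0^{p_0}\partial_\xi k\,dp+O(\mathsf e^{1/2}).$$

For $\zeta\ge-C$, the last integral is $O(\sqrt s\,\mathbf 1_{|\zeta|\le C})$. For $\zeta<-C$, integration by parts shows that it equals
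$$s\,k(\xi,1/s)/p_0+O(\sqrt s\,|\zeta|^{-3/2}).$$
The first term is present only if $p_0^2\gtrsim s$ and one stretch, say $r_1$, lies in the support of $U$. In that case $|A\zeta|\lesssim|p_1|+|p_{-1}|p_0^2/s^2$, and $|p_1|\le|p_0|+|Ar_1|$. Altogether,
$$(A'g)^2\lesssim\mathsf e+\varpi\sum_{z\in\{\zeta,r_0,r_1\}}\frac{(Az)^2}{1+z^2}.$$
Here $\varpi\le|s|$ is a smooth Lipschitz weight, comparable to $|s|$ in the region considered and supported in a similar region.

This gives $|h_*|\lesssim\mathsf e^{3/4}$. Finally, $\varpi|A^2z|\lesssim\mathsf e$, so
$$L(\varpi\,Az\arctan z)=\varpi\frac{(Az)^2}{1+z^2}+O(\mathsf e).$$
Summing over $z$ gives $k_*$.

**(c)** Write $\equiv$ for equality modulo $O(\mathsf e^{1/2})$ and modulo gradients and $L$-images of quadratic polynomials. From $Lr_1^2$ and (6.2) we get $p_0r_1\equiv p_1r_1\equiv0$. From $L(r_0r_1)$ and $L(p_0p_1)$ we get $p_0p_1\equiv0$. Then $L(p_0r_1)$ gives $p_0^2+r_0r_1\equiv r_1^2$, which proves (c). ∎

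## 7. Entropy production and energy bounds

### 7.1 Proof of Proposition 4.2

In $L^2(\tilde\nu)$ the noise is symmetric, and $\sum A_x-\sigma/2n$ generates a unitary group. Call $W(s,\omega)$ *admissible* if $\langle v,Wv\rangle$ is at most $n^2$ times the Dirichlet form of the noise. The Trotter formula and Fatou's lemma give, for admissible $W$ and $F\ge0$,
$$\mathbb E_{\tilde\nu}\Big[e^{\int(W-n\sigma/2)}F(\omega(t_*))\Big]\le\|F\|_{L^2(\tilde\nu)} .$$

In setting (I), the entropy inequality then gives
$$\mathbb E\max_{i\le I}\int W_i\le n(\mathfrak D-1)+\log I\tag{7.1}$$
for admissible $W_i$. Taking $F=\exp(c\sum\mathsf e_x)$ with $c$ small gives $\mathbb E\,\mathcal E(t_*)\lesssim\mathfrak D$.

In setting (S), apply the exponential bound on $k$ consecutive time windows, with a separate choice of $i$ in each. By Borel–Cantelli, the window averages of $\max_i\int(W_i-n\sigma/2)$ have upper limit at most $\log I$, almost surely under $\mathbb P_{\tilde\nu}$. By absolute continuity the same holds under the stationary law. Birkhoff's theorem gives (7.1).

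The choice $W=0$ shows that $\mathfrak D\ge1$. If $h_x$ is odd at $x$, then $\langle v,h_xv\rangle\le\|S_xv\|\,\|h_xv\|$. So $\pm an\sum h_x-(a^2/2\gamma)\sum h_x^2$ is admissible, which gives (4.1). Similarly, (4.2) follows from $\langle v,(\partial^*g)v\rangle=2\langle\partial_{p_0}v,gv\rangle$. ∎

### 7.2 Proof of Proposition 4.3

Let $\iota=1+\mathfrak D/n$ and $J=\sum_x\mathsf Ej_x$. For $|f|\lesssim\mathsf e$ we have $\sum_x|\mathsf EL\theta_xf|\lesssim\mathfrak D/n$ in setting (I). In setting (S) these terms vanish.

By (4.2), $\mathsf E(p_0^2+p_n^2)\lesssim\iota$. The equation for $\sum p_x$ then gives $|\sum\mathsf Ep_x|\lesssim\iota$. So $\mathfrak D\lesssim1+|J|$ for large $n$. Energy conservation gives $n\mathsf Ej_x=J+O(\mathfrak D)$, with no error in setting (S).

**Energy near the ends.** Let $a_0,a_1,a_2,\dots$ be $\mathsf Ep_0^2,\mathsf Er_1^2,\mathsf Ep_1^2,\dots$. The expressions for $L_n(p_xr_{x+1})$ and $L_n(p_xr_x)$ give
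$$a_i\le C_\varepsilon(\iota+a_0+\dots+a_{i-1})+\varepsilon a_{i+1}.$$
By induction, for each fixed $i$ and $\varepsilon$,
$$a_0+\dots+a_i\le C_\varepsilon\iota+\varepsilon a_{i+1}.\tag{7.2}$$
The same holds at the right end.

**Comparison of $\Phi$ with the energy.** Put $y_x=\mathsf E\theta_x\Phi$ and $v_x=\iota+\sum_{|x'-x|\le3}\mathsf E\,\mathsf e_{x'}$, for $1\le x\le n-1$. Extend both by constants outside this range. By Proposition 4.1(b) and (4.1),
$$y_{x+1}-y_x=-\mathsf Ej_x+b_x+\mathsf EL\theta_xf_*,\qquad b_x^2\lesssim d_xv_x,\qquad\sum_xd_x\lesssim\mathfrak D/n ,\tag{7.3}$$
where $b_x=\mathsf E\theta_xh_*$.

Let $k_x\propto e^{-|x|/K}$ have sum one, and let $m=k*v$. Sum Proposition 4.1(c) against $k$. The gradient contributes $O(m_x/K)$. By (7.2), the ends contribute $O(C_\varepsilon\iota+\varepsilon Km_x)$. Choose $K$ large and then $\varepsilon$ small. For a suitable constant $C$,
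$$z_x:=(k*y)_x+C\iota\approx m_x .$$

Now sum (7.3), and use (7.2) for the boundary terms. With $\bar v$ the average of $v_x$ over the chain,
$$|J|\lesssim C_\varepsilon\iota+\varepsilon\max m+(\mathfrak D\bar v)^{1/2},\qquad\max m\lesssim C_\varepsilon\iota+\varepsilon\max m+\mathfrak D+(\mathfrak D\bar v)^{1/2}.$$
These inequalities imply $\max m\lesssim\mathfrak D$ and $\mathfrak D\lesssim1+\bar v$.

In setting (I), regard $\mathfrak D$ as a function of the time horizon. Then $\bar v\lesssim\iota+\int_0^t\mathfrak D$, and Gronwall's lemma bounds $\mathfrak D$.

**The stationary state.** Take $t_*=1$ and suppose that $J\ge1$. The case $J\le-1$ is the same, starting from the right end. By (7.2) and (7.3),
$$z_1\lesssim C_\varepsilon\iota+\varepsilon m_1+C(\iota m_1)^{1/2},$$
so $z_1\lesssim\iota$. Convolving (7.3) with $k$ gives
$$z_{x+1}-z_x\le-\frac J{3n}+C\big((k*d)_xz_x\big)^{1/2}\le-\frac J{6n}+\frac{Cn}J(k*d)_xz_x .$$
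By concavity of the logarithm,
$$\log z_{x+1}-\log z_x\le-\frac J{6nz_x}+\frac{Cn}J(k*d)_x .$$
The last terms have sum $\lesssim\mathfrak D/J\lesssim1$. Thus $z_x\lesssim z_1\lesssim\iota$ for all $x$. Since also $z_x\gtrsim\iota$, summing over the chain gives $J\lesssim\iota\lesssim1+J/n$. Hence $J\lesssim1$.

This proves the first four bounds in both settings. Equicontinuity follows from (7.3).

**Suprema in time.** The generator $n^2L_n$ applied to the total energy is at most $Cn^2$. So $\mathbb E\sup\mathcal E\lesssim n$.

For $\mathcal E_\phi$, shift the weight $\phi$ so that it vanishes on the last few sites at each end, and write the increment of $n^{-1}\sum\phi\,e_x$ using Proposition 4.1(b). There are four terms.

- The $\Phi$ term is bounded by $C\int\mathcal E$.
- The $h_*$ term is controlled by (4.1) on a grid of $n^{10}$ times. Between grid points it is negligible, by Cauchy–Schwarz.
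- Since $|\phi'|\le\varepsilon n\phi+C_\varepsilon/n$, the increment involving $f_*$ is $\lesssim\varepsilon\sup\mathcal E_\phi+C_\varepsilon n^{-2}\sup\mathcal E$.
- Since $\phi'^2\lesssim\phi$, the martingale has bracket $\lesssim(\sup\mathcal E_\phi+n^{-2}\sup\mathcal E)\int\mathcal E$.

The Burkholder–Davis–Gundy inequality now gives $\mathbb E\sup\mathcal E_\phi\lesssim1$.

**Boundary values.** The Stein equation $(V'-\tau_-)\chi-T_-\chi'=\psi-\bar\psi(w_-)$ has a solution with $\chi,\chi'$ bounded. Then
$$L_n(p_0\chi(r_1))=\psi(r_1)-\bar\psi(w_-)+T_-\partial^*\big((p_1-p_0)\chi'-\tilde\gamma\chi\big),$$
and (4.2) applies.

By (4.2), the $\mathsf E$-means of $p_0p_1$, $p_0r_1$ and $p_0^2-T_-$ tend to zero. The expressions for $L_nr_1^2$, $L_n(p_1r_1)$ and $L_n(p_0r_1)$ then give $4\gamma y_1=t_*T_-+\tau_-\mathsf Er_1+o(1)$. This is the asserted limit. The right end is symmetric, up to $\mathsf E\theta_{n-1}\varphi_*$, which tends to zero by Section 6 and (4.1). ∎

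## 8. Local equilibrium: proof of Proposition 4.4

### 8.1 Uniform integrability

Fix $K$. Let $\chi$ be a smooth function of $\mathcal E$ with values in $[0,1]$, equal to $1$ for $\mathcal E\le K$ and to $0$ for $\mathcal E\ge2K$. We claim that $X=\langle\chi\mathsf e_0^2\rangle$ is bounded. In this bracket $\chi$ is not shifted.

On the support of $\chi$ we have $\sum\mathsf e_x\lesssim n$. So any bounded number of sites contributes $O(1)$ to $X$, and we may ignore the ends of the chain. Also $|L_n\chi|\lesssim(1+p_0^2+p_n^2)/n$, so the factor $\chi$ produces only $O(1)$ errors in Dynkin's formula below. A superscript $k$ denotes an average over $k$ consecutive sites.

*First step.* Let $\varphi$ be $p_0^4+r_0^4$ minus its mean on the slices of a box of $k$ particles, for the *harmonic* potential. That mean is $\lesssim(\mathsf e^k)^2$, uniformly in $k$.

The harmonic fields $A_x^0$ are antisymmetric on polynomials of degree at most $4$, for a Gaussian product. By Lemma A.1, their common kernel consists of functions constant on slices. So $\varphi=\sum A_x^0g_x$ with polynomials $g_x$ of degree at most $4$.

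The fields $A_x-A_x^0$ have bounded coefficients. Hence (2.1) gives $\varphi=Lf+\sum h_y+O(\mathsf e^{3/2})$, with $|f|+|h_y|\lesssim\mathsf e^2$. By (4.1),
$$|\langle\chi h_y\rangle|\lesssim n^{-1}\langle\chi\mathsf e^4\rangle^{1/2}\lesssim(1+X)^{1/2}.$$
Therefore
$$X\le C\langle\chi(\mathsf e^k)^2\rangle+C_k(1+X^{3/4}).$$

*Second step.* Let $b_x=k^{-2}\sum_{y,y'=1}^ke_{x+y-y'}$, and let $\bar b$ be its average over the bulk. Put $G_x=n^{-1}\sum_{y\le x}(b_y-\bar b)$. On the support of $\chi$, $G$ is bounded. Summation by parts gives
$$\langle\chi(e^k)^2\rangle=-\mathsf E\Big[\chi\sum_xG_x\nabla e_x\Big]+O(1).$$

Insert the representation of $\nabla e_0$. The odd terms contribute $O((1+X)^{1/2})$, by (4.1). Dynkin's formula leaves $\mathsf E[\chi\sum_x\theta_xf\,AG_x]$. Here $nAG_x$ is a combination of the currents $j_z$, with coefficients $O(1/k)$, for $z$ within $2k$ of $x$ or of the ends.

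The terms with $z$ within a fixed distance of $x$ contribute $O(X/k)$. The terms at the ends contribute $O(1)$. The other terms are odd at $z$, and for each $z$ their sum is $O(\mathsf e)$. They contribute $O((1+X)^{1/2})$.

Thus $\langle\chi(\mathsf e^k)^2\rangle\le CX/k+C_k(1+X)^{1/2}$. For large $k$, the two steps prove the claim.

The times at which $\mathcal E>K$ have expected measure $O(1/K)$, and $\sup\mathcal E_\phi$ is tight. So these times contribute little, in probability, to $\int n^{-1}\sum\zeta\mathsf e_x$ and to $\int n^{-2}\sum\zeta\mathsf e_x^2$. They also contribute little to $\int n^{-1}\sum\zeta\theta_xh_*^2$. Indeed $h_*^2\le C\mathsf e+Lk_*$, and $\int(1-\chi)n^{-1}\sum\zeta\theta_xLk_*\to0$ by Dynkin's formula.

Hence $\zeta\mathsf e$ and $\zeta h_*^2$ are uniformly integrable in probability, and the second limit of the proposition holds. Boundary layers are negligible for $\mathsf e$, because $\max_x\mathsf E\,\mathsf e_x\lesssim1$. It remains to treat bounded $\varphi$.

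### 8.2 One and two blocks

Let $\nu$ be a limit point of the space-time averaged laws. By (2.1) and (4.1), $\nu(A_xg)=0$ for every $g\in C_c^\infty$. By Lemma A.1, $\nu$ is uniform on the slices of every box. By the ergodic theorem and the equivalence of ensembles, $\nu$ is a mixture of the measures $\mu_w$, $w\in\overline{\mathcal D}$. So $\varphi^k$ may be replaced by $\bar\varphi(w^k)$, as $n\to\infty$ and then $k\to\infty$.

Let $\psi$ be smooth, bounded and Lipschitz. Let $2k\le z\le\delta n$, and let $F=F(w^k,\theta_zw^k)$ be smooth with compact support. Write
$$\theta_z\psi^k-\psi^k=\sum_ya_y\theta_y(Lf_\psi+h_\psi),$$
with $0\le a_y\le1$ and $O(z)$ terms. Multiply by $F$.

Each term $F\theta_yh_\psi$ has mean $O(1/n)$, by (4.1). So does each term of $\theta_yf_\psi\,AF$, unless $y$ is an end of one of the two blocks. Those terms have mean $O(1/k)$. Hence
$$|\langle F\,(\theta_z\psi^k-\psi^k)\rangle|\lesssim\delta+1/k .$$

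Replace $\psi^k$ by $\bar\psi(w^k)$, and let $F$ approximate $\bar\psi(w')-\bar\psi(w)$ on compact sets. Countably many functions $\bar\psi$ separate the points of $\overline{\mathcal D}$. So $w^k-\theta_zw^k\to0$ in measure, uniformly in $z$, as $n\to\infty$, $k\to\infty$ and $\delta\to0$. By uniform integrability, $w^k$ may be replaced by its average over $\delta n$ sites. This average is a continuous functional of $w^n$, and the proposition follows. ∎

## 9. The fluctuation–dissipation relation

Fix $w\in\mathcal D$ and $\mu=\mu_w$. Write $\|\cdot\|_p$ and $\|\cdot\|_{k,p}$ for the norms of $L^p(\mu)$ and $W^{k,p}(\mu)$.

### 9.1 The resolvent

Let $P^{(k)}_s$ be the semigroup of $\sum_{|x|\le k}(A_x+\gamma S_x)$. For smooth local $\varphi$ of mean zero, put
$$u=\int_0^te^{-zs}P_s^{(t^2)}\varphi\,ds,\qquad t\ge z^{-2}.\tag{9.1}$$
Since $V''$ is bounded, derivatives of $P_s^{(k)}\varphi$ at distance $k$ carry a factor $(Cs)^k/k!$, up to a bounded shift of $k$. So $(z-L)u-\varphi$ tends to zero in $\mathcal H$ faster than any power of $t$. Hence the closure of $L$ is maximal dissipative. Its adjoint $L^*$ is obtained by reversing all momenta.

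Let $\|u\|_+^2=\langle\!\langle u,-Su\rangle\!\rangle\ge2\|Qu\|_{\mathcal H}^2$. If $h$ is odd at $0$, then
$$|\langle\!\langle h,u\rangle\!\rangle|\le\|h\|_2\|u\|_+/\sqrt2 .\tag{9.2}$$
Put $u_z=(z-L)^{-1}j_0$. By (9.2), the quantity
$$c(z)=\langle\!\langle j_0,u_z\rangle\!\rangle=z\|u_z\|_{\mathcal H}^2+\gamma\|u_z\|_+^2$$
is bounded.

The function $(z-L^*)^{-1}j_0$ is $-u_z$ with the momenta reversed. So the resolvent identity gives
$$c(z)-c(z')=(z-z')\big(\langle\!\langle u_z,u_{z'}\rangle\!\rangle+O(1)\big).$$
Thus $c'\ge-C$, and $c(0+)$ exists. Moreover,
$$\gamma\|u_z-u_{z'}\|_+^2+z\|u_z\|_{\mathcal H}^2+z'\|u_{z'}\|_{\mathcal H}^2=(z+z')\langle\!\langle u_z,u_{z'}\rangle\!\rangle ,$$
and the right side tends to zero for $z'\le z/2\to0$. Hence
$$z\|u_z\|_{\mathcal H}^2\to0,\qquad Qu_z\text{ converges in }\mathcal H .\tag{9.3}$$

In $\mathcal H$ we have $Lp_0=L^*p_0=-2\gamma p_0$ and $\hat\jmath\perp p_0$. So $\kappa$ is well defined, and $c(0+)=\kappa T^2+\tau^2T/2\gamma$. By (9.2), $\kappa\le\overline{V''}/2\gamma$.

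**Duality.** Suppose that $h^0+\nabla\varphi=Lf+\sum h_y$, with $h^0$ odd at $0$. Take the covariance with $\sum_xx\,w_x$. This gives $\langle\!\langle\varphi,w_0\rangle\!\rangle=-\langle\!\langle f,\mathbf j_0\rangle\!\rangle$. Put $\mathbf u_z^*=(z-L^*)^{-1}\mathbf j_0$. As $z\mathbf u_z^*\to0$,
$$\langle\!\langle\varphi,w_0\rangle\!\rangle=\lim_{z\downarrow0}\langle\!\langle h^0-\tilde h,\mathbf u_z^*\rangle\!\rangle .\tag{9.4}$$
Take $h^0=0$ and $\varphi=e_0-\tau r_0$, using Proposition 4.1(a). Then (9.2) gives $\mathrm{Var}(e_0-\tau r_0)\lesssim\|\tilde h\|_2T\sqrt\kappa$. So $\kappa>0$.

The matrix $\langle\!\langle\boldsymbol\psi,w_0\rangle\!\rangle$ is invertible. Indeed, by Andréief's identity its determinant is an average of products $\det(1,r,\sqrt{1+r^2})\det(1,r,V)$ over three points, and these are positive by strict convexity. Define $\mathbf D(w)$ by
$$\langle\!\langle\Phi+\mathbf D\cdot\boldsymbol\psi,w_0\rangle\!\rangle=\big(\tau T/2\gamma,\ \kappa T^2+\tau^2T/2\gamma\big).$$
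Since $d\bar\varphi=\langle\!\langle\varphi,w_0\rangle\!\rangle\cdot d\lambda$, this is (4.3).

Suppose that $h_*+D\cdot\nabla\boldsymbol\psi$ has a representation with $\|\tilde h\|_2\le\varepsilon$, for some constant $D$. Then (9.4) with $h^0=j_0$ gives $|D-\mathbf D(w)|\lesssim\varepsilon$. The same representation works at nearby $w$. So it suffices to construct one, with the stated growth, for every $\varepsilon$. This will prove Proposition 4.5 and the continuity of $\mathbf D$ and $\kappa$.

### 9.2 Two ingredients

**Lemma 9.1.** *Smooth balanced functions, supported in compact families of nondegenerate slices, are dense in $\{r_0,e_0\}^\perp\subset\mathcal H$.*

*Proof.* Let $g$ be orthogonal to them. Decompose $g$ into Hoeffding components, indexed by finite sets of variables modulo translations. The components are invariant under exchanges of two stretches or of two momenta. A set of two or more variables has infinitely many inequivalent images, so its component vanishes. Thus $g=k(r_0)+l(p_0)$, and the sum of its translates over a box is constant on slices. Applying the fields $R_{xy}$ and $A_x$ of the appendix shows that $g$ is affine in $(r_0,e_0)$. ∎

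Let $B$ be the box $[-7\ell,7\ell]$. Let $\vartheta$ be a fixed smooth function of its mean stretch and mean energy, equal to $1$ near $w$ and compactly supported in $\mathcal D$. Define the *cost*
$$[\![\varphi]\!]=\inf\Big\{\Big(\sum_y\|h_y\|_2^2\Big)^{1/2}:\ \vartheta\varphi=Lf+\sum_yh_y\Big\}.$$
Here $f$ is a compactly supported function of the variables of $B$. Each $h_y$ is compactly supported in these variables, and may also depend, with linear growth, on the two momenta adjacent to $B$. The cost is a seminorm.

**Proposition 9.2 (Poincaré inequality).** *There is an absolute constant $k_*$ with the following property. For each $C_*$ there is $C$ such that, for large $\ell$,*
$$[\![\varphi]\!]\le C\ell\|\varphi\|_2+\ell^{-1}$$
*whenever $\varphi$ is smooth, depends only on the box $[-4\ell,4\ell]$, is balanced there, and satisfies $\|\varphi\|_8\le\ell^{C_*}$ and $\|\varphi\|_{k_*,8}\le e^{C_*\ell}$.*

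The proof is in Section 10.

### 9.3 Localization

Let $N_x=\partial_{r_x}^*\partial_{r_x}+\partial_{p_x}^*\partial_{p_x}$, with adjoints in $L^2(\mu)$, and $N^\pm=\sum_xe^{\pm x}N_x$. Let $\varrho(s)=\ell^{-1}\varrho_0(s/\ell)$, where $\varrho_0$ is a smooth probability density supported in $[1,2]$. Put
$$M=m(N^+)\,m(N^-),\qquad m(y)=\int\varrho(s)\exp(-e^{-s}y)\,ds .$$
This Markov operator commutes with the flips and does not enlarge the set of variables on which a function depends.

Since $V''$ is bounded, the commutator of $A$ with a partial derivative is a bounded combination of neighbouring partial derivatives. As $A$ is antisymmetric, $N=N^\pm$ satisfies
$$|\langle f,[A,N]g\rangle|\lesssim\|N^{1/2}f\|_2\|N^{1/2}g\|_2 .$$
Insert this in Duhamel's formula, and use
$$\int_{\mathbb R}e^{-s}y\exp(-2te^{-s}y)\,ds=\frac1{2t}.$$
We obtain
$$\|[A,M]\|_{L^2\to L^2}\lesssim\|\varrho\|_\infty\int_0^1\frac{dt}{\sqrt{t(1-t)}}\lesssim\frac1\ell .\tag{9.5}$$
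The one-site gradient bounds $\|\partial e^{-tN_x}\|_{L^p\to L^p}\lesssim t^{-1/2}$, for $1<p<\infty$, give in the same way a polynomial bound in $L^8$ for functions of $O(\ell)$ variables.

Take $z=\ell^{-2}$, and let $u$ be given by (9.1) with $\varphi=j_0$ and $t=z^{-2}$. Put $\mathcal U=\sum_{|x|\le\ell^{10}}\theta_xu$. Its $L^p$ norms are polynomial in $\ell$. Let $E$ be the conditional expectation given the sites in $[-3\ell,3\ell]$, and put $F=ME\,\mathcal U$.

The operator $M(1-E)$ is doubly exponentially small. So, up to $O(e^{-\ell})$ in $L^8$,
$$LF=zF-M\sum_xj_x+[A,M]E\,\mathcal U .$$
The smoothing by $M$ gives $\|F\|_{k,8}\le e^{C_k\ell}$ for every $k$. The Hoeffding decomposition gives $\|E\sum\theta_xg\|_2\lesssim\sqrt\ell\,\|g\|_{\mathcal H}$ for local $g$ of mean zero.

Let $a_x=\int_{|x|}^\infty\varrho$. Then $M\sum j_x-\sum a_xj_x$ lies in the range of $Q$ and has $L^2$ norm $O(\ell^{-1/2})$. For a constant $D$ to be chosen, put
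$$\mathcal S=\sum_xa_x\theta_x\big(j_0+\nabla(\Phi+D\cdot\boldsymbol\psi)\big)+LF .$$
By (9.3), $\|u\|_{\mathcal H}=o(\ell)$. So (9.5) gives
$$\|Q\mathcal S\|_2=o(\ell^{1/2}),\qquad\|zF\|_2=o(\ell^{-1/2}).$$

Since $PAP=0$, we have $P[A,M]E\,\mathcal U=P[A,M]EQ\,\mathcal U$. Choose a smooth local $v$ of mean zero within $\varepsilon$ of $\lim Qu_z$ in $\mathcal H$. Replacing $Qu$ by $v$ changes this term by $O(\varepsilon\ell^{-1/2})$.

The local functions $[A,\exp(-e^sN^\pm)]v$ have a fixed support and decay exponentially as $|s|\to\infty$. Let $\Gamma^\pm$ be their integrals over $s\in\mathbb R$. Then
$$[A,M]\sum_x\theta_xv=\sum_\pm\sum_x\varrho(\pm x)\,\theta_x\Gamma^\pm+O(\ell^{-3/2}).$$
Summing the gradient by parts, we obtain
$$P\mathcal S=\sum_\pm\sum_x\varrho(\pm x)\,\theta_x\Xi^\pm+O(\varepsilon\ell^{-1/2})\quad\text{in }L^2 ,$$
where $\Xi^\pm$ is $P\Gamma^\pm\pm(\Phi+D\cdot\boldsymbol\psi)$ minus its mean.

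Choose $D$ so that $\langle\!\langle\Xi^+,w_0\rangle\!\rangle=0$. The function $P\mathcal S$ is balanced, so it is uncorrelated with $\sum_{|x|\le4\ell}w_x$. This forces $\langle\!\langle\Xi^-,w_0\rangle\!\rangle=O(\varepsilon)$. By Lemma 9.1, each $\Xi^\pm$ is within $O(\varepsilon)$ in $\mathcal H$ of a function $\Psi^\pm$ of that lemma, which we may take even. The function
$$\varphi=P\mathcal S-\sum_\pm\sum_x\varrho(\pm x)\,\theta_x\Psi^\pm$$
is balanced, and $\|\varphi\|_2\lesssim\varepsilon\ell^{-1/2}$ for large $\ell$. It satisfies the hypotheses of Proposition 9.2, with $C_*$ independent of $\varepsilon$. Thus $[\![\varphi]\!]\lesssim\varepsilon\sqrt\ell$.

The sums of translates of $\Psi^\pm$ cost $O(\ell^{-1/2})$, by Lemma A.1 and (2.1). Also $[\![Q\mathcal S]\!]\le\|Q\mathcal S\|_2$. The terms $LF$ and $L\sum a_x\theta_xf_*$ have exponentially small cost, because $\vartheta Lf=L(\vartheta f)-fA\vartheta$ and $\mu(\vartheta\ne1)\le e^{-c\ell}$. Therefore $s=h_*+D\cdot\nabla\boldsymbol\psi$ satisfies
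$$\Big[\!\!\Big[\sum_xa_x\theta_xs\Big]\!\!\Big]\lesssim\varepsilon\sqrt\ell .$$

Proposition 4.1(a) gives a fixed representation of $s$. Using it on $(1-\vartheta)\sum a_x\theta_xs$ adds only exponentially small remainders. So $\sum a_x\theta_xs$ has a representation with $\|\tilde h\|_2\lesssim\varepsilon\ell$. The fixed representation also represents $s-\theta_xs$ with $\tilde h=0$. Dividing by $\sum a_x\approx\ell$ gives a representation of $s$ with $\|\tilde h\|_2\lesssim\varepsilon$ and the required growth. This proves Proposition 4.5. ∎

## 10. The Poincaré inequality

We first give a crude solver that loses powers of $\ell$. We then remove high frequencies by using the dynamics itself. Finally we treat low frequencies with the Bochner identity.

Let $\Omega^*$ be a compact family of nondegenerate slices of $B$ containing the support of $\vartheta$ in its interior. A star denotes a norm over $\Omega^*$. On $\Omega^*$ all variables are $O(\sqrt\ell)$. Let $A_B=\sum_{x\in B}A_x$, and let $\partial_B$ denote the derivatives in the two extreme stretches of $B$. For functions of the variables of $B$,
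$$[\![Q\varphi]\!]\le\|\varphi\|_2,\qquad[\![Lf]\!]\lesssim\ell^{-1/2}\|f\|_2,\qquad[\![A_Bf]\!]\lesssim\sqrt\ell\,\|f\|_2+\|\partial_Bf\|_2^* .\tag{10.1}$$
Integration by parts and Hölder's inequality give, for some $\alpha=\alpha(k)>0$,
$$\|\varphi\|_{k,4}\lesssim\ell^{C}\|\varphi\|_2^\alpha\,\|\varphi\|_{k+1,6}^{1-\alpha}.\tag{10.2}$$

Let $\Lambda$ be a box between $[-5\ell,5\ell]$ and $[-6\ell,6\ell]$, divided into blocks of $m$ particles. The integer $m$ is chosen last. We use the notation of the appendix. In particular $\Pi$ averages over the momentum sphere of each block.

### 10.1 A crude bound

**Lemma 10.1.** *There are absolute constants $k_1,C_1$ such that $[\![\varphi]\!]\lesssim\ell^{C_1}\|\varphi\|^*_{k_1,4}$ for smooth $\varphi$ balanced on $B$.*

*Proof.* Treat $B$ as a single block. By (A.1), (A.2) and (2.1), $(1-\Pi)\varphi$ has polynomial cost. Write $\Pi\varphi=\mathrm{div}\,\mathbf g$ by Lemma A.2. Cut $\mathbf g$ off to $\{K\ge\eta\}$ and smooth it slightly.

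By (A.5), the divergence of the resulting field is $\sum A_xg_x'$ minus a function annihilated by $\Pi$. Both terms have polynomial cost, uniformly in $\eta$, because $1/K$ has moments of order up to $c\ell$. The remainder tends to zero in $W^{k_0,2}(\Omega^*)$ as $\eta\to0$. Its cost tends to zero by Lemma A.1. ∎

### 10.2 Flows are cheap

For $I\subset\Lambda$ let $A_I=\sum_{x\in I}A_x$.

**Lemma 10.2.** *Let $Y$ be an iterated bracket of $d$ fields $A_I$, let $n_0\ge1$, and let $0<t\le1$. Assume that $Y$ is $A_x$, or a sum of fields $Z_x$ at mutual distance at least $3$, or else that $t\le\ell^{-C(d)}$. If $\varphi$ depends only on $\Lambda$ and $|h|\le t^d$, then*
$$[\![(e^{hY}-1)\varphi]\!]\lesssim(1+t\sqrt\ell)\|\varphi\|_2+\big(\ell^{C_2}t^{n_0}+\ell^{-\ell/2}\big)\|\varphi\|^*_{k_1+1,6}.$$
*The exponent $C_2$ is absolute. The implied constant depends on $d$ and $n_0$.*

*Proof.* We may assume $h=t^d$. Let $R_I$ reverse the momenta in $I$. Then $R_IA_BR_I=A_B-2A_I$. So $Y$ is a homogeneous Lie polynomial in a bounded number of fields $X_j=R_IA_BR_I$.

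A free nilpotent group is generated by the one-parameter groups of its generators. Using dilations, we find a product $W_t=\prod_ie^{c_itX_{j_i}}$ that agrees with $e^{t^dY}$ as a formal series up to order $n_0$. Its length is bounded in terms of $d$ and $n_0$.

Telescope $(W_t-1)\varphi$. Each term is $(R_I-1)\varphi'$ or $(e^{ctA_B}-1)\varphi'$, with $\|\varphi'\|_2=\|\varphi\|_2$. The first lies in the range of $Q$. The second is $A_Bf$ with $\|f\|_2\lesssim t\|\varphi\|_2$. By finite speed of propagation, $\|\partial_Bf\|_2^*\lesssim\ell^{-\ell/2}\|\varphi\|^*_{1,2}$. So (10.1) bounds the cost of all these terms.

It remains to compare $W_t$ with $e^{t^dY}$. The isotopy $W_te^{-t^dY}$ preserves $\mu$ and the slices. Its generating vector field vanishes to order $n_0$ at $t=0$.

Measure derivatives as multilinear maps for the supremum norm on the coordinates, and let $\mathfrak m=\max_{x\in B}\mathsf e_x$. The flows of the $X_j$ have bounded derivatives. On $\Omega^*$, the flow of $Y$ has derivatives polynomial in $\mathfrak m$, by our assumption on $Y$ and $t$. By Taylor's formula, the generating field and its derivatives of bounded order are $\lesssim t^{n_0}\mathfrak m^{C(d,n_0)}$.

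Every fixed moment of $\mathfrak m$ is $O(\ell)$. So Hölder's inequality gives
$$\|(W_t-e^{t^dY})\varphi\|^*_{k_1,4}\lesssim\ell^Ct^{n_0}\|\varphi\|^*_{k_1+1,6},$$
with $C$ independent of $d$ and $n_0$. This difference is balanced, and Lemma 10.1 applies. ∎

Call $\varphi$ *tame* if it depends only on $\Lambda$ and $\|\varphi\|_{k_1+3,7}$ is polynomial in $\ell$. We write $o$ for an error that can be made smaller than any given power of $1/\ell$, by taking $n_0$ and $m$ large.

Take $t=\ell^{-1/20}$ and $h=t^d$. Use the identity
$$Y\varphi=h^{-1}(e^{hY}-1)\varphi-h^{-1}\int_0^h(e^{sY}-1)Y\varphi\,ds .$$
For tame $\varphi$ and $Y\in\{A_x,Z_x\}$, it gives
$$[\![Y\varphi]\!]\lesssim\ell^{9/20}\big(\|Y\varphi\|_2+\ell^{1/10}\|\varphi\|_2\big)+o .\tag{10.3}$$
We also claim that, for tame $\varphi$,
$$[\![(1-\Pi)\varphi]\!]\lesssim\ell^{2/3}\|\varphi\|_2+o .\tag{10.4}$$

To prove (10.4), fix $c\in\{0,1,2\}$. Consider the pairs $(x,x+1)$ that lie within one block and have $x\equiv c$ modulo $3$. Let $\Pi_c$ average over the rotations of the momenta in all these pairs. Let $I$ be a uniform random subset of their left ends, so that $Y=[A_I,A_{I+1}]=\sum_{x\in I}Z_x$. Let $M_c$ be the average of $e^{hY}$ over $I$ and $h\in[0,1]$.

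$M_c$ is the identity on the range of $\Pi_c$. On the orthogonal complement its norm is uniformly less than one. Indeed, a nontrivial Fourier mode acquires a factor of modulus at most $|\cos hv|$, with $v\ge\frac12\inf V''$.

The operator $\Pi_0\Pi_1\Pi_2$ is a tensor product over blocks. By the factorization into plane rotations used for (A.2), its norm on $\ker\Pi$ is less than one, uniformly in $\ell$. So for $k=C\log\ell$, the operator $(M_0^kM_1^kM_2^k)^k$ differs from $\Pi$ by $o$ in $L^2$. It is an average of rotations of the momenta whose angles depend on the stretches, so it keeps $\|\varphi\|_{k_1+1,6}$ polynomial. By (10.2) and Lemma 10.1, the difference has cost $o$.

Each of the $3k^2$ factors splits into $O(\ell^{1/10})$ steps of Lemma 10.2. Each step costs $O(\ell^{9/20}\|\varphi\|_2)+o$. This proves (10.4).

### 10.3 High frequencies

Put $k_*=k_1+8$. Let $\varphi$ be as in Proposition 9.2, and suppose that $\|\varphi\|_{k_*,8}\le\Theta$ with $\ell^{C_0}\le\Theta\le e^{C\ell}$. We show how to replace $\Theta$ by $\Theta^{1/2}$.

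Cover the sites on which $\varphi$ depends by consecutive windows of $\rho$ sites, and add two more windows on each side. Call a configuration *good* if $|p_W|^2\ge\Theta^{-c}$ in each window $W$, and all variables in the windows are at most $\ell$ in modulus. The complement has probability $\lesssim\ell\,\Theta^{-c\rho/2}+e^{-\ell^{3/2}}$.

Let $\varsigma_W=|p_W|^{-2}\sum_{y\in W}p_y\partial_{p_y}$. Then
$$\partial_{p_x}-p_x\varsigma_W=\sum_{y\in W}\frac{p_yR_{yx}}{|p_W|^2},\qquad\partial_{r_x}-\partial_{r_{x+1}}+F_x\varsigma_W=\sum_{y\in W}\frac{p_yA_{x,y}}{|p_W|^2}.$$
The first identity also expresses $\varsigma_W-\varsigma_{W'}$ for adjacent windows. The last window does not act on $\varphi$.

By (A.1), there are therefore $O(\ell)$ iterated brackets $Y_i$ of the $A_x$, of length at most $d(\rho)$, with the following property. At good points, every coordinate direction on which $\varphi$ depends is a combination of the $Y_i$, modulo directions on which $\varphi$ does not depend. The coefficients are at most $\ell^{C(\rho)}\Theta^{2c}$.

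Let $h=\Theta^{-3c}$. Let $\varrho_1$ be a smooth, even, positive definite probability density supported in $[-1,1]$. Put
$$M_i=\int e^{hsY_i}\varrho_1(s)\,ds,\qquad\mathcal M=\prod_iM_i .$$
Then $\mathcal M\varphi$ is an average of $\varphi\circ T_{\mathbf s}$ over measure preserving maps $T_{\mathbf s}$, indexed by $\mathbf s=(s_i)$.

If $C_0$ is large, then at good points $\partial_{s_i}T_{\mathbf s}=h(Y_i+O(\ell^{C(\rho)}h))$. So $\mathbf s\mapsto T_{\mathbf s}\omega$ is a submersion onto the variables of $\varphi$. It has a right inverse bounded by $\ell^{C(\rho)}\Theta^{5c}$. Derivatives in $\omega$ can thus be converted into derivatives in $\mathbf s$, and integrated by parts. With a smooth cutoff $\chi$ to the good set, we get
$$\|\chi\mathcal M\varphi\|_{k_*,8}\le\big(\ell^{C(\rho)}\Theta^c\big)^{C_3}\|\varphi\|_8 ,$$
where $C_3$ is absolute.

Choose $c=1/4C_3$, then $\rho$ large, then $C_0$ large. The right side is then at most $\Theta^{1/2}$. Also, $(1-\chi)\mathcal M\varphi$ is at most $\Theta^{-P_0}$ both in $L^2$ and in $W^{k_1,4}(\Omega^*)$, for any prescribed absolute constant $P_0$.

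We now bound the cost of $(1-\mathcal M)\varphi$. Let $\varphi_i$ be the successive images of $\varphi$ under the $M_i$. We have $0\le M_i\le1$ and
$$1-M_i=\tfrac12\int(1-e^{hsY_i})(1-e^{-hsY_i})\varrho_1(s)\,ds .$$
Apply Lemma 10.2 with $t=h^{1/d}$ and $n_0$ large. It gives
$$[\![(1-M_i)\varphi_i]\!]\lesssim\big(\|\varphi_i\|_2^2-\|M_i\varphi_i\|_2^2\big)^{1/2}+\ell^{-4}.$$
By Cauchy–Schwarz, $[\![(1-\mathcal M)\varphi]\!]\lesssim\sqrt\ell\,\|\varphi\|_2+\ell^{-3}$.

Replace $\varphi$ by $\chi\mathcal M\varphi$ and repeat, with $\Theta$ running down the sequence $\ell^{C_02^j}$. The $L^2$ and $L^8$ norms do not increase. After $O(\log\ell)$ steps,
$$\varphi=\varphi^{\rm c}+\varphi^{\rm r}+\varphi_0 .$$
The three terms have the following properties.

- $\varphi^{\rm c}$ is balanced on $\Lambda$, and $[\![\varphi^{\rm c}]\!]\lesssim\sqrt\ell\log\ell\,\|\varphi\|_2+\ell^{-2}$.
- $\varphi^{\rm r}$ is $O(\ell^{-C_0P_0})$ in $L^2$ and in $W^{k_1,4}(\Omega^*)$.
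- $\varphi_0$ depends only on $[-9\ell/2,9\ell/2]$, with $\|\varphi_0\|_{k_*,8}\le\ell^{C_0}$ and $\|\varphi_0\|_2\le\|\varphi\|_2$.

### 10.4 Low frequencies

By (10.4), it remains to treat $\Pi\varphi_0$. Its mean $s$ on the slices of $\Lambda$ equals that of $-\varphi^{\rm r}$. Write $\Pi\varphi_0-s=\mathrm{div}\,\mathbf g$ by Lemma A.2.

Let $W_i=\sum_{|i'-i|\le2}(C+E_{i'}+1/K_{i'})$. For the field $D_j$, let $W_j$ refer to its block. Fix a large absolute constant $C_4$ and then a small absolute $\delta>0$. Let $\chi$ be a smooth cutoff equal to $1$ on
$$\Big\{\sum_iW_i^{C_4}\le C\ell,\quad\max_iW_i\le\ell^\delta\Big\},$$
and vanishing when either bound is doubled. For large $m$, Rosenthal's inequality gives $\mu(\chi\ne1)=o$.

Put $\tilde g_j=\chi g_j$. We may smooth it on an arbitrarily fine scale. The function $\Pi\varphi_0-\mathrm{div}\,\tilde{\mathbf g}$ is at most $\|s\|_2+o$ in $L^2$, and at most $\ell^{C+C_0}$ in $W^{k_1+1,6}$. Its sum with $\varphi^{\rm r}$ is balanced. If $P_0$ and $C_0$ are large, (10.2) and Lemma 10.1 bound the cost of this sum by $\ell^{-2}$. So we must show that
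$$[\![\mathrm{div}\,\tilde{\mathbf g}]\!]\lesssim\ell\|\varphi\|_2+o .\tag{10.5}$$

**Estimates on the flux.** By (A.4), on the support of $\chi$ we have $\max_jg_j^2\lesssim\ell\,\Psi''(\mathbf g,\mathbf g)$. So the Bochner identity (A.3) gives
$$\sum_j\|W_j^{C_4/2}\tilde g_j\|_2^2\lesssim\ell^2\|\varphi\|_2^2,\qquad\sum_{i,j}\|D_i\tilde g_j\|_2^2\lesssim\|\varphi\|_2^2+o .\tag{10.6}$$

The two particles adjacent to $\Lambda$ act through the derivatives in its extreme stretches and extreme block energies. Let $\mathsf T$ be one of these derivatives. Write $\mathsf T=\bar{\mathsf T}+\sum b_iD_i$ with $|b_i|\le1$. Here $\bar{\mathsf T}$ is the average of the derivatives of the same kind over $c\ell$ positions on which $\Pi\varphi_0$ does not depend.

Up to a constant on each slice, $\mathrm{div}(\bar{\mathsf T}\mathbf g)=\Psi''(\bar{\mathsf T},\mathbf g)$. On the support of $\chi$ we have $\Psi''(\bar{\mathsf T},\bar{\mathsf T})\lesssim1/\ell$. So this divergence has squared norm $\lesssim\|\varphi\|_2^2/\ell+o$. Apply (A.3) and (A.4) to $\bar{\mathsf T}\mathbf g$, and use (10.6) for $\sum b_iD_i$. We get
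$$\sum_j\|\mathsf T\tilde g_j\|_2^2\lesssim\ell\|\varphi\|_2^2+o .\tag{10.7}$$

**Realization of the flux.** By (A.5), for coarse $g$ we have $\mathrm{div}(gD_j)=\Pi\mathcal B_jg$. Here $\mathcal B_jg$ is a sum of at most two terms $Y(c_Yg)$, with $Y\in\{A_x,Z_x\}$ near $j$.

The difference $(1-\Pi)\mathcal B_jg$ is a combination, with coarse coefficients, of polynomials of degree at most $4$ in the momenta of two adjacent blocks. These polynomials are annihilated by $\Pi$. Each is therefore a sum of rotations $R_{y,y+1}$, within blocks, applied to polynomials. So
$$(1-\Pi)\mathcal B_jg=\sum_yZ_y(\mathcal L_{j,y}g),$$
with local first order operators $\mathcal L_{j,y}$. All coefficients and their derivatives of bounded order are $\lesssim W_j^C$, with $C$ absolute.

Let $\eta=\ell^{-1/5}$. Let $g_j'$ be the convolution of $\tilde g_j$ at scale $\eta$ in the directions $D_i$ of the blocks near $j$. Put $g_j''=\tilde g_j-g_j'$. On the support of $\chi$, these translations change the density and the weights by bounded factors.

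For $g'$, expand the brackets $Z_y$. This writes $\sum_j\mathrm{div}(g_j'D_j)$ as $\sum_xA_x\psi_x$. Each $\psi_x$ involves at most two nearby derivatives of the $g_j'$ with $j$ near $x$. It is even in all distant momenta. So in (2.1) only boundedly many flips act, and the terms $A_y\psi_x^o$ with $y$ distant are mutually orthogonal. Every derivative beyond the first costs a factor $1/\eta$. By (10.6) and (10.7),
$$\Big[\!\!\Big[\sum_j\mathrm{div}(g_j'D_j)\Big]\!\!\Big]^2\lesssim\big(\ell^2+\ell^{1+C\delta}\eta^{-4}\big)\|\varphi\|_2^2+o\lesssim\ell^2\|\varphi\|_2^2+o .$$

For $g''$, let $G_j^2=\sum_i\|D_i\tilde g_j\|_2^2$. Then $\|g_j''\|_2\lesssim\eta G_j$, and the nearby derivatives of $g_j''$ are $\lesssim G_j$. By (10.3) and (10.6),
$$\sum_j[\![\mathcal B_jg_j'']\!]\lesssim\ell^{9/20+C\delta}\sum_jG_j+o\lesssim\ell^{19/20+C\delta}\|\varphi\|_2+o .$$
The functions $(1-\Pi)\mathcal B_jg_j''$ belonging to distant blocks are orthogonal. So their sum has norm $\lesssim\ell^{C\delta}\|\varphi\|_2+o$. By (10.4), its cost is $\lesssim\ell^{2/3+C\delta}\|\varphi\|_2+o$.

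For small $\delta$ these bounds give (10.5). This proves Proposition 9.2. ∎

## Appendix A. Two divergence equations

Let $R_{xy}=p_x\partial_{p_y}-p_y\partial_{p_x}$ and $\partial_{q_x}=\partial_{r_x}-\partial_{r_{x+1}}$. Direct computation gives
$$\begin{gathered}Z_x:=[A_x,A_{x+1}]=V''(r_{x+1})R_{x,x+1},\qquad A_{x,y}:=[A_x,R_{xy}]=p_y\partial_{q_x}+F_x\partial_{p_y},\\ [A_{x,y},A_{x',y}]=F_x\partial_{q_{x'}}-F_{x'}\partial_{q_x}.\end{gathered}\tag{A.1}$$
We set $A_{x,x}=A_x$. Every $R_{xy}$ is an iterated bracket of the $R_{z,z+1}$. The fields $R_{xy}$, $A_{x,y}$ and $[A_{x,y},A_{x',y}]$ preserve $\mu_w$, and they span the tangent space of every nondegenerate slice.

A Haar distributed element of $SO(N)$ is a product of $N(N-1)/2$ rotations in adjacent coordinate planes. Let $\Pi$ be the average over the sphere of $N$ consecutive momenta. Telescoping gives
$$\varphi-\Pi\varphi=\sum_xR_{x,x+1}g_x ,\tag{A.2}$$
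where $g_x$ is an integral of rotated copies of $\varphi$, of total mass $O(N^2)$.

**Lemma A.1.** *Let $\varphi$ be smooth and balanced on a box, and supported in a compact family of nondegenerate slices. Then $\varphi=\sum A_xg_x$, with smooth $g_x$ supported in the same family. Moreover $\|g_x\|_{1,2}\le C\|\varphi\|_{k_0,2}$. The integer $k_0$ is absolute, and $C$ depends on the box and the family.*

*Proof.* Solve the Laplace equation on each slice, and expand the gradient of the solution in the spanning fields. This gives $\varphi=\sum_XXg_X$. A term $R_{xy}g$ is annihilated by $\Pi$, so (A.2) reduces it to terms $Z_x(g_x/V'')$. The identity $[X,X']g=X(X'g)-X'(Xg)$ then reduces all terms to the required form. The number of derivatives lost is bounded independently of the box. ∎

### Coarse variables

Divide a box of $O(\ell)$ particles into blocks of $m$. Let $K_i$ be the kinetic energy of block $i$, and $E_i=K_i+\sum V(r_x)$ its energy. The last stretch is assigned to the last block. A *coarse* function is a function of $\mathbf z=(r,E)$.

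In these coordinates the slices are convex subsets of affine subspaces, with density
$$e^{-\Psi},\qquad\Psi=-(m/2-1)\sum_i\log K_i .$$
Their tangent space has the basis $(D_j)$ formed by the constant fields $\partial_{r_x}-\partial_{r_{x+1}}$ and $\partial_{E_i}-\partial_{E_{i+1}}$. For $\mathbf g=\sum g_jD_j$, put $\mathrm{div}\,\mathbf g=\sum_j(D_jg_j-g_jD_j\Psi)$.

**Lemma A.2.** *Fix $k\ge3$ and $p>q\ge2$, and let $m$ be large. Consider any union of slices of energy at most $C\ell$. For smooth coarse $\varphi$ with slice mean $s$, there is $\mathbf g$ with $D_ig_j=D_jg_i$ and $\mathrm{div}\,\mathbf g=\varphi-s$, such that*
$$\|g_j\|_{k,q}\lesssim\ell^{C_k}\|\varphi\|_{k+1,p}.$$
*The exponent $C_k$ does not depend on $m$. Every field of this regularity with $D_ig_j=D_jg_i$ satisfies, on each slice,*
$$\|\mathrm{div}\,\mathbf g\|_2^2=\sum_{i,j}\|D_ig_j\|_2^2+\int\Psi''(\mathbf g,\mathbf g).\tag{A.3}$$

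*Proof.* For a vector $\zeta$ with stretch components $\zeta_x$,
$$\Psi''(\zeta,\zeta)=(m/2-1)\sum_i\Big(\frac{dK_i(\zeta)^2}{K_i^2}+\frac1{K_i}\sum_{x\in i}V''(r_x)\zeta_x^2\Big).$$
So the squared components of $\zeta$ in block $i$ are at most $C(C+E_i)^2$ times the $i$-th term. The $g_j$ are partial sums of the components of $\mathbf g$. By Cauchy–Schwarz,
$$\max_jg_j^2\lesssim\sum_i(C+E_i)^2\;\Psi''(\mathbf g,\mathbf g).\tag{A.4}$$

Let $\mathbf Z_t(\mathbf z)$ solve
$$d\mathbf Z=\sum_j\big(-D_j\Psi(\mathbf Z)\,dt+\sqrt2\,dB_j\big)D_j .$$
It preserves the slices and $\mu$. For large $m$ it does not reach $\{K_i=0\}$. By (A.4), its linearization contracts the norm $(\sum g_j^2)^{1/2}$ of tangent vectors at rate $c\ell^{-3}$.

Each higher derivative of $\mathbf Z_t$ is tangent, and so is the increment of each transversal first derivative. They solve the same linear equation, with sources that are products of lower derivatives and derivatives of $\Psi$. For large $m$, the derivatives of $\Psi$ have all the moments we need, uniformly in $t$ by stationarity.

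Duhamel's formula and Hölder's inequality now give polynomial bounds, by induction on the order. These bounds carry a factor $e^{-c't/\ell^3}$ as soon as one of the directions is tangent. Hence
$$g_j=-\int_0^\infty D_j\,\mathbb E\,\varphi(\mathbf Z_t)\,dt$$
has the stated properties. Identity (A.3) follows by two integrations by parts. There are no boundary terms, since the density vanishes to high order at $K_i=0$. ∎

Finally we relate the $D_j$ to the dynamics. In the coordinates $(r,K)$, put $X_x=\partial_{q_x}+F_x\partial_{K_i}$ for $x$ in block $i$, and $X_i'=\partial_{K_i}-\partial_{K_{i+1}}$. Each $D_j$ is either some $X_x$, or some $X_i'$, or $X_x-V'(r_{x+1})X_i'$ with $x$ the last site of block $i$.

Let $x$ lie in block $i$, and let $x'$ be the last site of that block. Since $\Pi p_x^2=2K_i/m$, every coarse $g$ satisfies
$$\mathrm{div}(gX_x)=\Pi A_x\Big(\frac{mp_xg}{2K_i}\Big),\qquad\mathrm{div}(gX_i')=-\Pi Z_{x'}\Big(\frac{m^2p_{x'}p_{x'+1}\,g}{4K_iK_{i+1}V''(r_{x'+1})}\Big).\tag{A.5}$$
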